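\documentclass[a4paper]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\begin{document}

\title{Finite State Backward Equations and the Intractability of Multistage Stochastic Linear Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Using backward difference equations on finite state spaces, we determine the complexity of multistage stochastic linear programming at fixed accuracy, in the standard model where decisions do not influence the noise. It is PSPACE-complete to distinguish programs of value $1$ from programs of value at most $\varepsilon$. This holds with bounded variables, complete recourse, coefficients in $\{-1,0,1\}$, and one independent fair coin per stage, entering only the right hand side. We also show, with no complexity assumption, that the number of scenarios which must be observed is $d^{\Theta(T)}$, where $d$ is the dimension and $2\leq T\leq d^{1/7}$ is the horizon. These results settle the case left open by Dyer and Stougie, and prove the intractability at moderate accuracy anticipated by Shapiro and Nemirovski. An application to constrained linear quadratic control is given.
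\end{abstract}

\section{Introduction}

Multistage stochastic linear programming is a basic model of planning under uncertainty. Decisions $x_0,\dots,x_T\in\mathbb{R}^d$ are taken in turn, so as to maximise an expected linear reward under constraints of the form
\[A_tx_t+B_tx_{t-1}\leq b_t.\]
The data are random and are revealed stage by stage. Each decision may depend on the data already seen, but has no effect on the law of the data to come.

The general methods for this problem are exponential in either $T$ or $d$. Sampling methods use polynomially many scenarios for fixed $T$, with a degree that grows with $T$ \cite{Shapiro2006, Swamy2012}. For stagewise independent data, dual dynamic programming uses polynomially many iterations for fixed $d$, with a degree that grows with $d$ \cite{Lan2022, Zhang2022}. The lower bounds in \cite{Reaiche2016, Zhang2022} concern these particular methods.

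Shapiro and Nemirovski \cite{Shapiro2005} argued that multistage programs are intractable even at moderate accuracy, but did not prove it. Dyer and Stougie \cite{Dyer2006} obtained PSPACE-hardness for a nonstandard model, in which decisions change the probabilities, and left the standard model open. The $\#$P-hardness of two stage programs with fixed recourse \cite{Dyer2006, Hanasusanto2016} concerns exponentially small errors. Exogenous noise can also help a great deal: optimal stopping with bounded rewards can be solved to any fixed accuracy in time polynomial in $T$, given only a simulator \cite{Chen2018}.

Here we show that multistage linear programs are PSPACE-hard at fixed accuracy, under assumptions which make them easy for each fixed $T$. We also show that every algorithm which learns the data by observing scenarios needs $d^{\Omega(T)}$ of them, matching the sampling methods up to the constant in the exponent. To our knowledge, neither statement was known before.

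We write the noise as in the theory of finite state backward stochastic difference equations of Cohen and Elliott \cite{Cohen2010}. There a finite state is written as a basis vector, so that every function of it is linear, and vector valued backward equations are compared one step at a time. Our flow variables encode a controlled state in a similar way. A class of nonlinear backward equations is then represented exactly by linear programs, and their values can be bounded by comparison.

We first fix the model and prove the representation. We then construct a backward equation which evaluates a quantified Boolean formula, and finally one whose initial value cannot be found from few observations of its terminal condition.

\section{Dynamics}

Let $X_1,\dots,X_T$ be independent and uniformly distributed on the standard basis $\{e_1,\dots,e_N\}$ of $\mathbb{R}^N$. Put $X_0=e_1$ and $\mathcal{F}_t=\sigma(X_0,\dots,X_t)$. Any vector valued function of $X_t$, including a constant, has the form $C_tX_t$ for a matrix $C_t$. A star denotes transposition. Inequalities and positive parts of vectors are taken componentwise.

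\begin{definition}
A \textbf{program} of width $d$ and horizon $T$ consists of deterministic matrices $A_t,B_t\in\mathbb{R}^{d\times d}$ and $C_t\in\mathbb{R}^{d\times N}$, for $0\leq t\leq T$, and an $\mathcal{F}_T$-measurable vector $c\in\mathbb{R}^d$. A \textbf{policy} is an adapted process $x_0,\dots,x_T$ in $[0,1]^d$. With $x_{-1}=0$, its residuals are
\[r_t=A_tx_t+B_tx_{t-1}-C_tX_t,\]
and it is \textbf{feasible} if $r_t\leq0$ for all $t$. We write
\[V=\max_{x\text{ feasible}}E[c^*x_T],\qquad \bar V=\max_{x}E\Big[c^*x_T-\sum_{t=0}^T\|r_t^+\|_1\Big].\]
\end{definition}

A stage with fewer than $d$ variables or rows is padded with zeros. After introducing variables for $r_t^+$, the problem defining $\bar V$ is a multistage linear program with complete recourse, in which any row may be violated at unit cost.

\begin{definition}\label{def:regular}
A program is \textbf{regular} if
\begin{enumerate}[(i)]
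\item the matrices have entries in $\{-1,0,1\}$, and $c\in\{0,1\}^d$,
\item the choice $x_t=0$ gives $r_t\leq0$, for every $x_{t-1}\in[0,1]^d$ and every value of $X_t$,
\item every feasible policy has $0\leq c^*x_T\leq1$,
\item $V=\bar V$.
\end{enumerate}
\end{definition}

These conditions exclude difficulties caused by large numbers, hidden infeasibility or rare large rewards. By (iv), a lower bound for computing $V$ also applies to the complete recourse problem.

An \emph{observation} is the evaluation of $c$ on one path $(X_1,\dots,X_T)$, which the algorithm may choose. The following upper bounds are standard; for the second, see \cite{Shapiro2006}.

\begin{lemma}\label{lem:upper}
Consider regular programs, and let $0<\varepsilon\leq1/2$.
\begin{enumerate}[(i)]
\item If $c$ is deterministic, $V$ can be computed to within $\varepsilon$ in space polynomial in $d$, $N$, $T$ and $\log(1/\varepsilon)$.
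\item In general, $V$ can be computed to within $\varepsilon$, with probability at least $2/3$, from $(dT/\varepsilon)^{O(T)}$ observations.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $V=\bar V=Q_0(0)$, where $Q_{T+1}(x)=c^*x$ and
\[Q_t(x)=\max_{x'\in[0,1]^d}\Big\{E[Q_{t+1}(x')|\mathcal{F}_t]-\|(A_tx'+B_tx-C_tX_t)^+\|_1\Big\}.\]
Rounding a policy to a grid of mesh $\delta$ changes the penalised reward by at most $3(T+1)d^2\delta$. On such a grid the recursion can be evaluated depth first, which gives (i).

Each $Q_t$ has values in $[0,d]$ and is $d^2$-Lipschitz for the maximum norm. Suppose $E[Q_{t+1}|\mathcal{F}_t]$ is replaced by an average over $b\geq 2$ independent draws of $X_{t+1}$. By Hoeffding's inequality on a grid of mesh $1/b$, the expected uniform error is $O(d^2\sqrt{(\log b)/b})$. The recursion is nonexpansive in the uniform norm, so these errors add over the stages. A random tree with $b^T$ leaves, where $b$ is polynomial in $dT/\varepsilon$, therefore gives (ii).
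\end{proof}

\section{A Representation Theorem}

Sequential problems with discrete decisions are known to be hard \cite{Papadimitriou1985}, and hard to approximate \cite{Condon1997}. Their hardness usually disappears when the decisions are relaxed to a convex set.

\begin{example}\label{ex:relax}
Suppose $n$ Boolean variables are set alternately by a controller and by a coin, and the controller wishes to satisfy a list of clauses. Relax the variables to $[0,1]$, and require the literals of each clause to sum to at least $1$. If every clause contains two of the controller's variables, then choosing $1/2$ throughout always succeeds.

Writing the whole assignment as one basis vector would make the relaxation exact, but would need $2^n$ coordinates. We therefore look for hard problems in which the controlled part of the state takes only polynomially many values.
\end{example}

\begin{definition}
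A \textbf{network} has disjoint finite sets of vertices $S_0,\dots,S_T$, and a finite set $D(v)$ of arcs leaving each vertex $v$. Write $D_t$ for the set of arcs leaving $S_t$. Each $a\in D_t$ carries
\begin{enumerate}[(i)]
\item row vectors $K_0(a),\dots,K_t(a)\in\{0,1\}^N$,
\item a set of heads $H(a)\subseteq S_{t+1}$, if $t<T$,
\item an $\mathcal{F}_T$-measurable reward $c(a)\in\{0,1\}$, if $t=T$.
\end{enumerate}
The arc is \textbf{open} if $O(a):=\prod_{s\leq t}K_s(a)X_s$ equals $1$, and is otherwise closed.
\end{definition}

The \emph{backward equation} of the network is
\begin{equation}\label{eq:backward}
Y_t(v)=\max_{a\in D(v)}O(a)W_t(a),\qquad
W_t(a)=\begin{cases}\sum_{v'\in H(a)}E[Y_{t+1}(v')|\mathcal{F}_t],&t<T,\\ c(a),&t=T,\end{cases}
\end{equation}
for $v\in S_t$ and $a\in D_t$. An empty maximum is zero. Backward induction gives a unique solution, which is adapted and nonnegative.

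\begin{remark}
Let $M_{t+1}=X_{t+1}-E[X_{t+1}|\mathcal{F}_t]$. By the martingale representation in \cite{Cohen2010}, equation (\ref{eq:backward}) has the form $Y_t=\Phi_t(Y_{t+1}-Z_tM_{t+1})$. If $\Phi_t$ were invertible, this would be the equation of that paper with driver $y-\Phi_t^{-1}(y)$. Our $\Phi_t$ need not be invertible, so we argue directly. It does preserve the componentwise order, which is what comparison by backward induction requires.
\end{remark}

A \emph{flow} is a family of nonnegative random variables $y(a)$, with $y(a)$ being $\mathcal{F}_t$-measurable for $a\in D_t$, which vanishes on closed arcs and satisfies
\begin{equation}\label{eq:supply}
\sum_{a\in D(v)}y(a)\leq z(v)
\end{equation}
at every vertex. Here the \emph{supply} $z(v)$ is $1$ for $v\in S_0$, and is $\sum_{a:\,v\in H(a)}y(a)$ otherwise.

\begin{definition}
A network is \textbf{normalised} if $W_t(a)\leq1$ for every arc, and every flow has $z(v)\leq1$ for all $v$ and $\sum_{a\in D_T}c(a)y(a)\leq1$.
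\end{definition}

If $S_0$ is a single vertex and no arc has more than one head, the network is normalised. Indeed, $W\leq1$ by induction, and the total flow in each layer is at most $1$.

The \emph{program of the network} has variables $x_0(a),\dots,x_t(a)$ for each $a\in D_t$. The variable $x_s(a)$ belongs to stage $s$, and is subject to
\begin{equation}\label{eq:capacity}
x_s(a)\leq K_s(a)X_s\quad(0\leq s\leq t),\qquad x_s(a)\leq x_{s-1}(a)\quad(1\leq s\leq t).
\end{equation}
We put $y(a)=x_t(a)$, impose (\ref{eq:supply}) at stage $t$ for each $v\in S_t$, and take the reward $\sum_{a\in D_T}c(a)y(a)$. The earlier variables of an arc record whether it is still available, so that stage $s$ involves only $x_s$, $x_{s-1}$ and $X_s$.

\begin{theorem}\label{thm:rep}
The program of a normalised network is regular, and
\[V=\bar V=\sum_{v\in S_0}Y_0(v).\]
\end{theorem}

\begin{proof}
Conditions (i) and (ii) of Definition \ref{def:regular} are clear from (\ref{eq:supply}) and (\ref{eq:capacity}). Take any policy, feasible or not, and set
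\[G_t=\sum_{a\in D_t}y(a)W_t(a),\qquad I_t=\sum_{v\in S_t}z(v)Y_t(v).\]
Then $G_T=c^*x_T$ and $I_0=\sum_{v\in S_0}Y_0(v)$. By (\ref{eq:backward}), $G_t=E[I_{t+1}|\mathcal{F}_t]$ for $t<T$.

Let $\pi(v)$ be the positive part of the residual of (\ref{eq:supply}). Let $\pi(a)$ be the sum of the positive parts of the residuals of (\ref{eq:capacity}). Every row is counted exactly once, so these quantities add up to $\sum_t\|r_t^+\|_1$. If $a\in D_t$ is closed, then $K_s(a)X_s=0$ for some $s\leq t$, and hence
\begin{equation}\label{eq:closed}
y(a)=\big(x_s(a)-K_s(a)X_s\big)+\sum_{s<u\leq t}\big(x_u(a)-x_{u-1}(a)\big)\leq\pi(a).
\end{equation}
If $a\in D(v)$ is open, then $W_t(a)\leq Y_t(v)$. As $W$ and $Y$ lie in $[0,1]$, we obtain
\begin{equation}\label{eq:compare}
G_t\leq\sum_{v\in S_t}Y_t(v)\sum_{a\in D(v)}y(a)+\sum_{a\in D_t}\pi(a)
\leq I_t+\sum_{v\in S_t}\pi(v)+\sum_{a\in D_t}\pi(a).
\end{equation}
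Taking expectations and summing over $t$ gives $V\leq\bar V\leq I_0$. For a feasible policy, (\ref{eq:closed}) shows that $y$ is a flow, which proves condition (iii).

For the reverse inequality, construct a flow forwards in time. At each vertex with an open arc, send the whole supply along an open arc with the largest $W_t(a)$. Then $G_t=I_t$ for all $t$, so $E[G_T]=I_0$. Normalisation gives $y(a)\leq O(a)$. We therefore obtain a feasible policy by setting, for $a\in D_t$,
\[x_t(a)=y(a),\qquad x_s(a)=\prod_{u\leq s}K_u(a)X_u\quad(s<t).\]
Hence $V\geq I_0$.
\end{proof}

\begin{remark}
Writing a dynamic program as a flow problem is classical; see \cite{Martin1990} for hypergraphs. What matters here is that the vertices record only the controlled state. The history of the noise has $N^t$ possible values, but enters only through the linear constraints (\ref{eq:capacity}).
\end{remark}

\section{A Hardness Theorem}

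Consider a quantified formula $\mathsf{Q}_1w_1\cdots\mathsf{Q}_nw_n\,\phi(w)$. Each $\mathsf{Q}_i$ is $\forall$ or $\exists$, and $\phi$ is a conjunction of clauses, each with between one and three literals on distinct variables. Deciding whether such a formula is true is PSPACE-complete \cite{Stockmeyer1973}.

We recall the arithmetisation behind the theorem $\mathrm{IP}=\mathrm{PSPACE}$, due to Lund, Fortnow, Karloff and Nisan \cite{Lund1992} and Shamir \cite{Shamir1992}, with the degree reduction of Shen \cite{Shen1992}. We treat the clauses one at a time, so that every step is local.

For a finite field $\mathbb{F}$, let $\mathcal{P}$ be the set of polynomials over $\mathbb{F}$ in one variable of degree at most two. For $w\in\mathbb{F}^n$, write $w[i\to\alpha]$ for the result of replacing $w_i$ by $\alpha$.

\begin{lemma}\label{lem:arith}
Let the formula have $n'$ clauses, and put $L=(n+1)(n+n')$. There are polynomials $f_0,\dots,f_L$ on $\mathbb{F}^n$, of degree at most two in each variable, such that $f_L=1$, the truth value of the formula is $f_0(0)$, and
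\begin{equation}\label{eq:arith}
f_{l-1}(w)=\Gamma_l\big(w,\,f_l(w[i_l\to\cdot\,])\big),\qquad1\leq l\leq L.
\end{equation}
The indices $i_l$ and maps $\Gamma_l:\mathbb{F}^n\times\mathcal{P}\to\mathbb{F}$ are computable in polynomial time, and $\Gamma_l$ depends on at most three specified coordinates of $w$.
\end{lemma}

\begin{proof}
A clause is represented on $\{0,1\}^n$ by the multilinear polynomial $\chi=1-\prod(1-\ell)$, where $\ell$ runs over its literals $w_i$ or $1-w_i$. We use four kinds of step, with $i=i_l$ and $\Gamma_l(w,p)$ as follows:
\[\begin{array}{ll}
\chi(w)p(w_i)&\text{for a clause $\chi$, with $w_i$ one of its variables,}\\
p(0)p(1)&\text{for }\forall w_i,\\
p(0)+p(1)-p(0)p(1)&\text{for }\exists w_i,\\
(1-w_i)p(0)+w_ip(1)&\text{for linearisation in }w_i.
\end{array}\]
Starting from $f_L=1$, apply the steps for all the clauses, and then those for $\mathsf{Q}_n,\dots,\mathsf{Q}_1$. Follow each of these by linearisation in $w_1,\dots,w_n$.

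Every clause or quantifier step acts on a multilinear polynomial, so no individual degree exceeds two. On $\{0,1\}^n$, linearisation changes no values, and the other steps perform the corresponding Boolean operations. Hence $f_0(0)$ is the truth value.
\end{proof}

\begin{theorem}\label{thm:pspace}
Fix $0<\varepsilon<1$. Given a regular program with $N=2$ and deterministic $c$, it is PSPACE-complete to distinguish $V=1$ from $V\leq\varepsilon$.
\end{theorem}

\begin{proof}
Membership follows from Lemma \ref{lem:upper}. For hardness, take a quantified formula, and let $k$ be the least integer with $q:=2^k\geq2L/\varepsilon$. Let $\mathbb{F}$ be the field with $q$ elements. As $q$ has polynomial size, this field can be constructed in polynomial time.

Put $T=kL$. Read the $l$th block of $k$ coins, $X_{k(l-1)+1},\dots,X_{kl}$, as a uniform element $\eta_l\in\mathbb{F}$. Define
\[\eta_0=0,\qquad R_0=0\in\mathbb{F}^n,\qquad R_l=R_{l-1}[i_l\to\eta_l].\]
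Each coordinate of $R_l$ equals $\eta_j$ for a known, deterministic $j\leq l$.

We now define a network. The set $S_0$ contains only the constant polynomial $1$, and each other $S_t$ is a copy of $\mathcal{P}$.
\begin{enumerate}[(a)]
\item If $k$ does not divide $t$, each $p\in S_t$ has one arc, which is always open and leads to $p\in S_{t+1}$.
\item If $t=kl<T$, then for $p\in S_t$ and $p'\in S_{t+1}$ consider the condition
\begin{equation}\label{eq:check}
\Gamma_{l+1}(R_l,p')=p(\eta_l).
\end{equation}
It depends on at most four of the blocks $\eta_1,\dots,\eta_l$. For each assignment of values to these blocks which satisfies it, include an arc from $p$ to $p'$, open exactly when the blocks take those values.
\item If $t=T$, then for each $p\in S_T$ and $\alpha\in\mathbb{F}$ with $p(\alpha)=1$, include an arc from $p$ with reward $1$, open exactly when $\eta_L=\alpha$.
\end{enumerate}
Each opening condition prescribes some past coins, so it has the required product form. There are at most $q^{10}$ arcs in each layer, and the program can be written down in polynomial time. The network has one initial vertex and single heads, so it is normalised. By Theorem \ref{thm:rep}, the program is regular and $V=Y_0(1)$.

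We claim that, for $0\leq l\leq L$ and $p\in S_{kl}$,
\begin{equation}\label{eq:claim}
Y_{kl}(p)=1\ \text{ if }p(\eta_l)=f_l(R_l),\qquad Y_{kl}(p)\leq\frac{2(L-l)}{q}\ \text{ otherwise.}
\end{equation}
For $l=L$ this follows from (c). Suppose it holds for $l+1$. By (a) and (b), equation (\ref{eq:backward}) gives
\[Y_{kl}(p)=\max\big\{E[Y_{k(l+1)}(p')|\mathcal{F}_{kl}]:p'\text{ satisfies (\ref{eq:check})}\big\}.\]
Let $\hat p=f_{l+1}(R_l[i_{l+1}\to\cdot\,])$, an $\mathcal{F}_{kl}$-measurable element of $\mathcal{P}$. By construction and (\ref{eq:arith}),
\[\hat p(\eta_{l+1})=f_{l+1}(R_{l+1}),\qquad\Gamma_{l+1}(R_l,\hat p)=f_l(R_l).\]

If $p(\eta_l)=f_l(R_l)$, then $\hat p$ satisfies (\ref{eq:check}) and $Y_{k(l+1)}(\hat p)=1$. Hence $Y_{kl}(p)=1$.

Otherwise, every $p'$ satisfying (\ref{eq:check}) differs from $\hat p$, and so agrees with it at no more than two points. As $\eta_{l+1}$ is uniform and independent of $\mathcal{F}_{kl}$,
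\[E[Y_{k(l+1)}(p')|\mathcal{F}_{kl}]\leq\frac2q+\frac{2(L-l-1)}{q}.\]
This proves (\ref{eq:claim}). Taking $l=0$, we find $V=1$ if the formula is true, and $V\leq2L/q\leq\varepsilon$ if it is false.
\end{proof}

\begin{remark}
The estimate (\ref{eq:claim}) is the usual analysis of the protocol in \cite{Shamir1992, Shen1992}. The obstacle in Example \ref{ex:relax} is avoided because the prover influences only $O(\log L)$ bits of the verifier's memory. The rest of that memory, the point $R_l$, is a function of the noise alone.
\end{remark}

Thus, unless $\mathrm{BPP}=\mathrm{PSPACE}$, no randomised polynomial time algorithm has a fixed additive error below $1/2$. An error of $1/2$ is achieved by ignoring the input. In applications one often wants only the first decision, but this is hard as well.

\begin{corollary}
For the programs of Theorem \ref{thm:pspace}, it is PSPACE-hard to find an $x_0$ which is the first decision of some feasible policy with expected reward at least $V-1/5$.
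\end{corollary}

\begin{proof}
Take the network above with $\varepsilon=1/10$, and call its value $V'$. Add a separate path from the initial vertex to the last layer. Its final arc has reward $1$ and is open when $X_T=e_1$, and its other arcs are always open. The new program is regular, with value $\max(V',1/2)$.

Let $\lambda$ be the component of $x_0$ on the first arc of the new path. By (\ref{eq:compare}), a feasible policy earns at most $G_0\leq\lambda/2+(1-\lambda)V'$ in expectation. A policy as in the statement therefore has $\lambda\leq2/5$ if $V'=1$, and $\lambda\geq1/2$ if $V'\leq1/10$.
\end{proof}

The next problem would be solved by a Riccati recursion if the decisions were not confined to a box.

\begin{corollary}
For $N=2$ and matrices with entries in $\{-1,0,1\}$, it is PSPACE-hard to decide whether
\[\min E\Big[\sum_{t=0}^T\|A_tx_t+B_tx_{t-1}-C_tX_t\|_2^2\Big],\]
taken over adapted processes in $[0,1]^d$, equals $0$ or is at least $1$.
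\end{corollary}

\begin{proof}
Take the program constructed in Theorem \ref{thm:pspace}, with $\varepsilon=1/2$. Add variables $s_t\in[0,1]^d$. Consider the $\Lambda=(T+1)d+1$ affine expressions given by $c^*x_T-1$ and the components of $r_t+s_t$.

If $V=1$, the optimal policy in the proof of Theorem \ref{thm:rep} has residuals in $[-1,0]$ and reward $1$ on every path. Taking $s_t=-r_t$ makes all the expressions vanish.

If $V\leq1/2$, the expected sum of their absolute values is at least $1-\bar V\geq1/2$ under any policy. By the Cauchy--Schwarz inequality, the expected sum of their squares is at least $1/(4\Lambda)$. Repeating each expression $4\Lambda$ times gives the result.
\end{proof}

We can also use the continuous distributions considered in \cite{Dyer2006, Hanasusanto2016}.

\begin{corollary}
Suppose the right hand side at each stage is an affine function of an independent uniform variable on $[0,1]$, and all coefficients are integers of polynomial magnitude. It is PSPACE-hard to compute $\bar V$ to within $1/4$.
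\end{corollary}

\begin{proof}
Take the program of Theorem \ref{thm:pspace} with $\varepsilon=1/10$. Let $\zeta_1,\dots,\zeta_T$ be the uniform variables, and put $\kappa=20dT$ and $\gamma_t=(\kappa(2\zeta_t-1)+1)/2$. For $t\geq 1$, replace $X_t$ by $(\beta_t,1-\beta_t)^*$, where $\beta_t\in[0,1]$ is a new variable. Add two rows whose positive parts sum to
\[2d|\gamma_t-\beta_t|=2d|\gamma_t-\hat\beta_t|+2d|\hat\beta_t-\beta_t|,\]
where $\hat\beta_t$ is the point of $[0,1]$ nearest to $\gamma_t$.

The original penalty is $2d$-Lipschitz in $\beta_t$, so $\beta_t=\hat\beta_t$ is optimal. The first term on the right has mean $d(\kappa-1)^2/(2\kappa)$. Moreover, $\hat\beta_t$ equals the fair coin $\mathbf{1}_{\{\zeta_t>1/2\}}$ except with probability $1/\kappa$. Replacing it by this coin changes the value by at most $2dT/\kappa=1/10$.

After that replacement, information beyond the coins is of no use: by concavity, a policy does no better than its conditional expectation given the coins, which is adapted to them. The new value is therefore within $1/10$ of $V-dT(\kappa-1)^2/(2\kappa)$, and an error of $1/4$ still separates the two cases.
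\end{proof}

\section{Observing the Reward}

We now suppose that the matrices and the law of $X$ are known, and that $c$ can be learnt only through observations. Computation is free. One observation suffices to simulate a call to a sampler which continues a given history and reports the data along it. Our lower bound therefore also holds in the conditional sampling model of \cite{Shapiro2006, Swamy2012}.

Let $m$ be a prime, and let $\Xi$ be the set of the $N=m^2$ affine maps from $\mathbb{F}_m$ to itself. Identify $X_t$, for $t\geq1$, with a uniform element $\xi_t\in\Xi$, and let $\xi_0$ be the zero map. Two distinct elements of $\Xi$ agree at no more than one point. For $t\geq 1$ and $i\neq j$, the values $\xi_t(i)$ and $\xi_t(j)$ are independent and uniform.

A \emph{node} of depth $t$ is a word $h\in\Xi^t$, and its children are the words $h\xi$. Choose a root label $j_0\in\{0,1\}$, and a permutation $s_h$ of $\mathbb{F}_m$ for each node of depth less than $T$. Label the nodes by
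\begin{equation}\label{eq:labels}
J(\emptyset)=j_0,\qquad J(h\xi)=s_h\big(\xi(J(h))\big).
\end{equation}

\begin{lemma}\label{lem:gap}
There are matrices of width at most $3(T+1)m^5$, depending only on $m$ and $T$, and a fixed function $c$ of $J(\xi_1\cdots\xi_T)$, with the following property. For every choice of $j_0$ and the permutations, the program is regular, with $V=1$ if $j_0=0$ and $V\leq T/m$ if $j_0=1$.
\end{lemma}

\begin{proof}
Write $J_t=J(\xi_1\cdots\xi_t)$. A \emph{plan} is a triple $p=(i,u,j)\in\mathbb{F}_m^3$. It is \emph{live} at time $t$ if $\xi_t(i)=u$. It stands for the instruction to move from state $i$ to state $j$ in that event.

For $t\geq1$, let $S_t$ consist of all pairs $(p,u')$ with $p$ a plan and $u'\in\mathbb{F}_m$. Let $S_0$ consist of those pairs with $p=(0,0,0)$. For $p=(i,u,j)$, the vertex $(p,u')\in S_t$ has one arc $(p,p')$ for each plan of the form $p'=(j,u',j')$. This arc is open when $p$ is live at time $t$. If $t<T$, its heads are the $m$ vertices $(p',u'')$. If $t=T$, its reward is $1$ when $j=J_T$ and $u'=0$, and is otherwise $0$. There are at most $(T+1)m^5$ arcs, which gives the bound on the width.

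The quantity $W_t(p,p')$ depends only on $p'$. Put $U_t(j)=\sum_{u'}\max_{j'}W_t(j,u',j')$. Then $\sum_{v\in S_0}Y_0(v)=U_0(0)$, and (\ref{eq:backward}) gives
\[U_T(j)=\mathbf{1}_{\{j=J_T\}},\qquad W_{t-1}(i,u,j)=E\big[\mathbf{1}_{\{\xi_t(i)=u\}}U_t(j)\big|\mathcal{F}_{t-1}\big].\]
We claim that
\begin{equation}\label{eq:U}
U_t(j)=\theta_t+(1-\theta_t)\mathbf{1}_{\{j=J_t\}},\qquad\theta_t=1-(1-1/m)^{T-t}.
\end{equation}
This holds at time $T$. Suppose it holds at time $t\geq 1$, and write $h=\xi_1\cdots\xi_{t-1}$. If $i=J_{t-1}$, then $J_t=s_h(u)$ on the event $\{\xi_t(i)=u\}$. Choosing $j=s_h(u)$ for each $u$ gives $U_{t-1}(i)=1$. If $i\neq J_{t-1}$, then, given $\mathcal{F}_{t-1}$, the label $J_t$ is uniform and independent of $\xi_t(i)$. In that case $U_{t-1}(i)=\theta_t+(1-\theta_t)/m=\theta_{t-1}$. This proves (\ref{eq:U}), and shows also that $W\leq1$.

It remains to bound the flows. The supply at $(p,u')\in S_t$ does not depend on $u'$; call it $z_t(p)$. Let $\sigma_t$ be the sum of $z_t(p)$ over the plans live at time $t$, so that $\sigma_0=1$. For any map $\psi:\mathbb{F}_m\to\mathbb{F}_m$, consider the arcs of $D_t$ of the form $((i,u,j),(j,\psi(j),j'))$. They leave one vertex for each plan, and are closed unless that plan is live. Their total flow is therefore at most $\sigma_t$.

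Taking $\psi=\xi_{t+1}$ gives $\sigma_{t+1}\leq\sigma_t$, so $\sigma_t\leq1$ for all $t$. Taking $\psi$ constant then bounds every supply, and the total reward, by $1$. The network is normalised, and the result follows from Theorem \ref{thm:rep}, equation (\ref{eq:U}) and $\theta_0\leq T/m$.
\end{proof}

From now on the permutations are independent and uniformly distributed. We shall move an algorithm up the tree one level at a time, reducing at each step the number of nodes it examines. Checking a guessed label is cheaper than finding an unknown one, so we count the two separately. Fix an integer $\mu\geq2$ with $\mu^3\leq m$.

\begin{definition}
A \textbf{strategy of depth $t$} is a randomised procedure which makes a bounded number of adaptive requests about nodes $h$ of depth $t$, and then outputs a bit. A request either \textbf{reads} $J(h)$, or \textbf{tests} whether $J(h)$ equals a specified value. No node may be tested more than $\mu^2/2$ times. A node is \textbf{touched} if it is the subject of any request.
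\end{definition}

\begin{lemma}\label{lem:lift}
For each strategy of depth $t\geq1$ there is a strategy of depth $t-1$ whose output has the same law, for either value of $j_0$, and for which
\[\alpha_{t-1}\leq\beta_t+\frac{2\alpha_t}{\mu},\qquad\beta_{t-1}\leq\frac{\alpha_t}{\mu}.\]
Here $\alpha$ and $\beta$ denote the expected numbers of nodes touched and read, respectively, for that value of $j_0$.
\end{lemma}

\begin{proof}
Condition on the labels at depth $t-1$. By (\ref{eq:labels}), the families of labels belonging to different parents are independent. The law of the family with parent $h$ depends only on $J(h)$; call it $\nu_{J(h)}$. The new strategy runs the old one and invents the answers. It suffices to answer each request about a child of $h$ according to its conditional law under $\nu_{J(h)}$, given the earlier answers about children of $h$. Successive conditioning then shows that the whole record of requests and answers has the correct law.

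Consider such a request. Let $\Sigma\subseteq\Xi$ index the children of $h$ touched so far, including the current one. The new strategy can find the joint law of their labels by the following procedure, which we call \emph{consulting} $h$.
\begin{enumerate}[(a)]
\item If $|\Sigma|>\mu$, read $J(h)$.
\item If $|\Sigma|\leq\mu$, test whether $J(h)=j$ for every $j$ at which two distinct members of $\Sigma$ agree, omitting tests already made. If a test has succeeded, $J(h)$ is known. If none has, the values $\xi(J(h))$, for $\xi\in\Sigma$, are distinct. Under $\nu_{J(h)}$, the labels of these children then form a uniformly distributed tuple of distinct elements, whatever the value of $J(h)$.
\end{enumerate}
In either case the required conditional law can be computed. All tests of $h$ arise from pairs among its first $\mu$ touched children, so there are at most $\mu^2/2$ of them.

The new strategy consults $h$ before each answer, with one exception. Suppose the request is a test, $|\Sigma|\leq\mu$, and $h$ has never been consulted. Then it tosses a coin with success probability $2/m$. On failure it answers `no', without touching $h$. On success it consults $h$, computes the correct conditional probability $\varrho$ of `yes', and answers `yes' with probability $m\varrho/2$.

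This gives the correct law provided $\varrho\leq2/m$. In the exceptional case, all earlier requests about children of $h$ were tests answered `no', and there were at most $\mu^3/2\leq m/2$ of them. Under $\nu_{J(h)}$ each single label is uniform, so these answers have joint probability at least $1/2$. Hence $\varrho\leq2/m$, as required.

We now count. A node is read only if more than $\mu$ of its children are touched, which bounds $\beta_{t-1}$. A node is touched only if it is read, or one of its children is read, or one of its coins succeeds. At most one coin is tossed for each test of the old strategy, so the expected number of successes is at most
\[\frac2m\cdot\frac{\mu^2}{2}\,\alpha_t\leq\frac{\alpha_t}{\mu}.\]
Adding the three contributions bounds $\alpha_{t-1}$.
\end{proof}

\begin{theorem}\label{thm:samples}
There is an absolute constant $d_0$ with the following property. For $d\geq d_0$ and $2\leq T\leq d^{1/7}$, there is a family of regular programs of width $d$ and horizon $T$, with $N\leq d$ and with common matrices, such that
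\begin{enumerate}[(i)]
\item each member has $V=1$ or $V\leq1/10$,
\item any randomised algorithm which decides between these cases with probability at least $2/3$, for every member, needs at least $d^{(T-1)/40}$ observations in the worst case.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a prime $m$ with $d^{1/6}/2\leq m\leq d^{1/6}$. For large $d$ we have $m\geq10T$, and hence $3(T+1)m^5\leq d/2$. The programs of Lemma \ref{lem:gap}, padded to width $d$, satisfy (i).

Put $\lambda=\lfloor m^{1/6}\rfloor$ and $\mu=\lambda^2$. We may assume $\lambda\geq2$. An observation reveals no more than the label of one node of depth $T$. An algorithm making at most $n$ observations therefore gives a strategy of depth $T$ with $\alpha_T=\beta_T\leq n$. Apply Lemma \ref{lem:lift} repeatedly. At each step,
\[\alpha_{t-1}+\lambda\beta_{t-1}\leq\Big(\frac{2}{\lambda^2}+\frac1\lambda\Big)\alpha_t+\beta_t\leq\frac2\lambda(\alpha_t+\lambda\beta_t).\]
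We arrive at a strategy of depth $0$, with the same output law as the algorithm, for which $\alpha_0\leq2\lambda n(2/\lambda)^T$.

This strategy has no information about $j_0$ until it touches the root. The probability $\alpha_0$ that it does so is therefore the same for both values of $j_0$, and its two output laws differ in total variation by at most $\alpha_0$. Correctness of the algorithm forces $\alpha_0\geq1/3$. Thus
\[n\geq\frac1{12}\Big(\frac\lambda2\Big)^{T-1}\geq\Big(\frac{\lambda}{24}\Big)^{T-1}.\]
For large $d$ we have $\lambda/24\geq d^{1/36}/48\geq d^{1/40}$, which proves (ii).
\end{proof}

With Lemma \ref{lem:upper}, this shows that the number of observations needed at accuracy $1/4$ is $d^{\Theta(T)}$ throughout the stated range. The lower bound also applies in the usual oracle model of convex optimisation, with known and stagewise independent noise.

\begin{corollary}
The same lower bound holds for programs with known constraints and reward $g(x_T)$, where $g:[0,1]^d\to[0,1]$ is deterministic, concave and $2$-Lipschitz for $\|\cdot\|_1$, and an observation returns the value and a supergradient of $g$ at a chosen point.
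\end{corollary}

\begin{proof}
To the programs of Lemma \ref{lem:gap}, add variables $\rho_t$ constrained to equal $(X_1,\dots,X_t)$, by copying $\rho_{t-1}$ and appending $X_t$. The width remains at most $d$. For a path $h$, let $e_h$ be the corresponding value of $\rho_T$, and define
\[g(x,\rho)=\min\Big\{1,\ \min_h\big(c(h)^*x+2\|\rho-e_h\|_1\big)\Big\}.\]
Each $e_h$ is a vertex of the cube, so $\|\rho-e_h\|_1$ is affine on the cube. Hence $g$ has the stated properties.

Distinct vectors $e_h$ are at distance at least $2$. It follows that $g(x_T,\rho_T)=c^*x_T$ for every feasible policy, so the value is unchanged. It also follows that, at a given point, at most one $h$ has $\|\rho-e_h\|_1<1$. The terms for the other paths exceed $1$ in a neighbourhood of that point. One evaluation of $c$ therefore determines $g$ on that neighbourhood, and so supplies a value and a supergradient.
\end{proof}

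\begin{remark}
For Markov decision processes, an exponential lower bound follows by hiding a reward at one leaf of a tree which the controller can steer through \cite{Kearns2002}. That argument is unavailable here. Every path has probability $N^{-T}$ whatever the decisions, so changing one reward has almost no effect on the value. The labels (\ref{eq:labels}) instead spread the information about $j_0$ over the whole tree.
\end{remark}

\begin{remark}
We have not optimised the constant $1/40$, and our results say nothing about a fixed decision dimension. Accuracy has been measured against the range of rewards of feasible policies. If it is measured against Euclidean diameters and Lipschitz constants, our gap becomes inverse polynomial in $d$ and $T$. In that normalisation, Theorem \ref{thm:samples} rules out any bound on the number of observations which is polynomial jointly in the dimension, the horizon and the inverse accuracy.
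\end{remark}

\begin{thebibliography}{99}

\bibitem{Chen2018} Y. Chen and D.~A. Goldberg. Polynomial time algorithm for optimal stopping with fixed accuracy. arXiv:1807.02227.

\bibitem{Cohen2010} S.~N. Cohen and R.~J. Elliott. A general theory of finite state backward stochastic difference equations. \emph{Stochastic Processes and their Applications}, 120:442--466, 2010.

\bibitem{Condon1997} A. Condon, J. Feigenbaum, C. Lund and P. Shor. Random debaters and the hardness of approximating stochastic functions. \emph{SIAM Journal on Computing}, 26:369--400, 1997.

\bibitem{Dyer2006} M. Dyer and L. Stougie. Computational complexity of stochastic programming problems. \emph{Mathematical Programming}, 106:423--432, 2006.

\bibitem{Hanasusanto2016} G.~A. Hanasusanto, D. Kuhn and W. Wiesemann. A comment on ``Computational complexity of stochastic programming problems''. \emph{Mathematical Programming}, 159:557--569, 2016.

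\bibitem{Kearns2002} M. Kearns, Y. Mansour and A.~Y. Ng. A sparse sampling algorithm for near-optimal planning in large Markov decision processes. \emph{Machine Learning}, 49:193--208, 2002.

\bibitem{Lan2022} G. Lan. Complexity of stochastic dual dynamic programming. \emph{Mathematical Programming}, 191:717--754, 2022.

\bibitem{Lund1992} C. Lund, L. Fortnow, H. Karloff and N. Nisan. Algebraic methods for interactive proof systems. \emph{Journal of the ACM}, 39:859--868, 1992.

\bibitem{Martin1990} R.~K. Martin, R.~L. Rardin and B.~A. Campbell. Polyhedral characterization of discrete dynamic programming. \emph{Operations Research}, 38:127--138, 1990.

\bibitem{Papadimitriou1985} C.~H. Papadimitriou. Games against nature. \emph{Journal of Computer and System Sciences}, 31:288--301, 1985.

\bibitem{Reaiche2016} M.~M.~C.~R. Reaiche. A note on sample complexity of multistage stochastic programs. \emph{Operations Research Letters}, 44:430--435, 2016.

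\bibitem{Shamir1992} A. Shamir. IP $=$ PSPACE. \emph{Journal of the ACM}, 39:869--877, 1992.

\bibitem{Shapiro2006} A. Shapiro. On complexity of multistage stochastic programs. \emph{Operations Research Letters}, 34:1--8, 2006.

\bibitem{Shapiro2005} A. Shapiro and A. Nemirovski. On complexity of stochastic programming problems. In \emph{Continuous Optimization}, pages 111--146. Springer, 2005.

\bibitem{Shen1992} A. Shen. IP $=$ PSPACE: simplified proof. \emph{Journal of the ACM}, 39:878--880, 1992.

\bibitem{Stockmeyer1973} L.~J. Stockmeyer and A.~R. Meyer. Word problems requiring exponential time. In \emph{Proceedings of the Fifth ACM Symposium on Theory of Computing}, pages 1--9, 1973.

\bibitem{Swamy2012} C. Swamy and D.~B. Shmoys. Sampling-based approximation algorithms for multistage stochastic optimization. \emph{SIAM Journal on Computing}, 41:975--1004, 2012.

\bibitem{Zhang2022} S. Zhang and X.~A. Sun. Stochastic dual dynamic programming for multistage stochastic mixed-integer nonlinear optimization. \emph{Mathematical Programming}, 196:935--985, 2022.

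\end{thebibliography}

\end{document}
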